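# On Totally Geodesic Subvarieties for the Hodge Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the totally geodesic complex submanifolds of a quasi-projective variety equipped with the Hodge metric of an integral variation of Hodge structure. They are the slices of finitely many algebraic subvarieties which are locally Riemannian products, and the closed ones are algebraic. If the monodromy is simple and the variety is not of Shimura type, the proper ones are not Zariski dense, and only finitely many of the maximal ones are rigid. This applies to the Siegel metric on $\mathcal M_g$ for $g\ge4$, and to the Hodge metric on Calabi–Yau moduli spaces with full monodromy.

## Introduction

A variety with an immersive period map carries a natural Kähler metric, the Hodge metric (cf. [Lu]). On moduli of non-hyperelliptic curves it is the Siegel metric. On a subvariety of a Shimura variety, with the adjoint variation, it is the induced Bergman metric. We study the following problem.

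**Problem 0.1.** *Describe the totally geodesic complex submanifolds of such a variety $M$. Are the closed ones algebraic? If $M$ is not of Shimura type, can the proper ones be Zariski dense, and can there be infinitely many maximal ones?*

Yau asked the finiteness question for the Weil–Petersson metric on moduli of Calabi–Yau manifolds. Hu, Shi, Yu and Zuo list it with the other questions in [HSYZ, §1]. Problem 0.1 transposes their list to the Hodge metric, where it makes sense for every immersive period map.

The closest earlier results are of two kinds.

(1) Let $M$ lie in a Shimura variety. The subvarieties of $M$ which are totally geodesic *in the ambient variety* are the weakly special ones [Mo]. Their finiteness properties are due to Clozel and Ullmo [CU], [Ul], and [CFG] studies them in the Torelli locus. Being totally geodesic *in $M$* is weaker. It holds, for example, for the fixed loci of finite groups of isometries, such as loci of curves with automorphisms.

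(2) For the intrinsic geometry, finiteness is known for non-arithmetic ball quotients [BU], [BFMS]. For the Weil–Petersson metric on Calabi–Yau moduli with full monodromy, [HSYZ] proves non-density, and algebraicity and bounded degree of the maximal loci. It proves finiteness under a hypothesis at the boundary. That paper uses that the tangent bundle fills a whole Hodge bundle, and that Hodge loci are atypical in level at least three [BKU].

Both properties fail for $\mathcal M_g$, and for general $M$. The equations of a totally geodesic submanifold may then define a typical intersection. Our additional step is to record its normal directions too. The Ax–Schanuel theorem then shows that their translates under a Levi subgroup remain tangent to $M$, and this forces a Shimura factor.

The sections have the following contents.

(1) Section 1 collects the facts we use on monodromy and functional transcendence.

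(2) Section 2 introduces *geodesic products*. Such a product is an algebraic subvariety $Y\subset M$ which, near a general point, splits isometrically as $D\times Z\times T$ according to a rational splitting of its monodromy. Here $D$ is open in a Hermitian symmetric domain, and the *fibres* $D\times Z\times\{t\}$ are totally geodesic in $M$. Its *slices* are the submanifolds $D'\times Z\times\{t\}$ with $D'\subset D$ totally geodesic.

**Theorem 0.2.** *Let $\Sigma$ be any collection of totally geodesic submanifolds of $M$. There are finitely many geodesic products $Y_1,\dots,Y_k$ such that every member of $\Sigma$ is a slice of some $Y_j$. They can be chosen so that the members which are slices of $Y_j$ are Zariski dense in $Y_j$.*

Taking for $\Sigma$ all totally geodesic submanifolds gives the classification. Call a totally geodesic submanifold *rigid* if no open subset of it carries a non-zero parallel normal vector field. We deduce three corollaries.

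**Corollary 0.3.** *The Zariski closure of a totally geodesic submanifold is totally geodesic. A Zariski closed subset of $M$ contains only finitely many maximal rigid totally geodesic subvarieties.*

We say that $M$ is *of Shimura type* if its monodromy domain is Hermitian symmetric and the period map to that domain is a local isomorphism.

**Corollary 0.4.** *Assume that the monodromy Lie algebra of $M$ is $\mathbb Q$-simple and that $M$ is not of Shimura type.*

*(i) The totally geodesic submanifolds of dimension less than $\dim M$ all lie in one proper Zariski closed subset.*

*(ii) Each of them lies in a maximal proper totally geodesic subvariety, and these subvarieties have bounded degree.*

*(iii) Only finitely many of these maximal subvarieties are rigid. If the holomorphic bisectional curvature of $M$ is negative, there are only finitely many altogether.*

The hypotheses hold in the following cases:

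- the non-hyperelliptic locus of $\mathcal M_g$, for $g\ge4$;
- Calabi–Yau moduli spaces of dimension at least two, in weight at least three, with full symplectic or orthogonal monodromy;
- smooth Hodge generic subvarieties, of positive dimension and codimension, of a Shimura variety with $\mathbb Q$-simple adjoint group.

Example 2.4 shows that rigidity cannot be dropped from (iii) in this generality.

**Corollary 0.5.** *Under the same hypotheses, the holomorphic isometries between connected open subsets of $M$ are branches of finitely many algebraic correspondences. For the Siegel metric on $\mathcal M_g$ with $g\ge 4$, each of them sends every curve to an isomorphic curve.*

(3) Section 3 proves Theorem 0.2.

(4) Section 4 combines it with Ratner's theorem to answer the algebraicity question, with no assumption of maximality or on the monodromy.

**Theorem 0.6.** *An irreducible closed analytic subset of $M$ with totally geodesic smooth locus is algebraic.*

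All these results concern the Hodge metric. We do not prove Yau's conjecture for the Weil–Petersson metric [HSYZ, Conjecture E].

### Convention

$M$ is a smooth connected quasi-projective complex variety of dimension $m$. It carries a polarized integral variation of Hodge structure $\mathbb V$ with immersive period map. We fix a level structure, so that the monodromy is trivial modulo some $N\ge3$. Zariski closures of its subgroups are then connected.

Submanifolds are complex, connected, locally closed and of positive dimension, except that the factors of a product may be points. Subvarieties are algebraic and irreducible. A subvariety is called totally geodesic, or rigid, if its smooth locus is.

## 1. Preliminaries

The flat bundle $\mathcal V$ of $\mathbb V$ and its Hodge filtration $F^\bullet$ are algebraic. So are the flat subbundles of its tensor constructions over any smooth subvariety.

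At $x\in M$, let $\mathfrak{gl}^i$ be the space of endomorphisms of $\mathcal V_x$ of type $(i,-i)$. The differential of the period map identifies $T_xM$ with an *abelian* subspace of $\mathfrak{gl}^{-1}$. In this way $TM$ is an algebraic subbundle of $\mathrm{Gr}_F^{-1}\mathrm{End}\,\mathcal V$.

**Definition 1.1.** The *Hodge metric* is $\langle X,X'\rangle=\mathrm{tr}(XX'^*)$, where $*$ is the adjoint for the Hodge inner product. We use the same formula on all of $\mathfrak{gl}^{-1}$.

Put
$$\mathcal W=\bigotimes_p\Lambda^{\mathrm{rk}F^p}\mathcal V,\qquad L=\bigotimes_p\det F^p\subset\mathcal W,$$
and let $\Omega$ be a local generator of $L$. The line $L$ is the top Hodge piece of $\mathcal W$, and it determines $F^\bullet$. The polarization gives a flat Hermitian form $h$ on $\mathcal W$, which we take positive on $L$.

For $X,X'\in\mathfrak{gl}^{-1}$, a computation in each tensor factor gives
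$$h(X\Omega,\Omega)=0,\qquad h(X\Omega,X'\Omega)=-\langle X,X'\rangle\,h(\Omega,\Omega).\tag{1}$$
For $X\in TM$ we have
$$\nabla_X\Omega=X\Omega+\big(\partial\log h(\Omega,\Omega)\big)(X)\,\Omega.\tag{2}$$
Hence the Hodge metric has potential $-\log h(\Omega,\Omega)$, and is Kähler. In particular a submanifold $S$ is totally geodesic if and only if the orthogonal complement $NS\subset TM|_S$ of $TS$ is a holomorphic subbundle.

Let $W_S$ be the flat subbundle of $\mathcal W|_S$ spanned, in local flat frames, by the vectors $\Omega(s)$ for $s\in S$. The next lemma and its proof adapt [HSYZ, Lemma 2.1].

**Lemma 1.2.** *If $S$ is totally geodesic and $s\in S$, then $(N_sS)\Omega\subset W_S^\perp$, and*
$$T_sS=\{X\in T_sM: X\Omega\in W_S\}.$$

*Proof.* Let $\nu$ be a local holomorphic section of $NS$. The function $(\partial\log h(\Omega,\Omega))(\nu)$ is holomorphic on $S$, since its derivative along $\bar X$ is $-\langle\nu,X\rangle=0$. By (2), $\nu\Omega$ is a holomorphic section of $\mathcal W|_S$.

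The function $h(\nu\Omega(s),\Omega(s'))$ is holomorphic in $s$, antiholomorphic in $s'$, and zero for $s=s'$. It therefore vanishes identically, which is the first assertion.

By (2), $(T_sS)\Omega\subset W_S$. By (1) and the first assertion, no non-zero $X\in N_sS$ has $X\Omega\in W_S$. ∎

For a locally closed subvariety $Y\subset M$, let $\mathbf H_Y$ be the Zariski closure of the monodromy of $Y_{\rm sm}$. We write $\mathfrak h_Y$ both for its rational Lie algebra and for the corresponding complex subalgebra at any point. We use the following standard facts.

- **(H1)** $\mathbf H_Y$ is semisimple and normal in the derived generic Mumford–Tate group of $Y$ [An]. Hence $\mathfrak h_Y$ and its ideals are graded and stable under $*$. Points outside a countable union of proper subvarieties of $Y$ are Hodge generic in $Y$ [CDK].
- **(H2)** The lifted period map of $Y_{\rm sm}$ takes values in an $\mathbf H_Y(\mathbb R)^+$-orbit $D_Y$, the *monodromy domain*. It is open in the flag variety $\check D_Y=\mathbf H_Y(\mathbb C)L$. In particular $T_yY\subset\mathfrak h_Y^{-1}$. A decomposition of $\mathfrak h_Y$ into ideals decomposes $D_Y$ as a product (cf. [BKU, §4]).
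- **(H3)** A non-zero rational ideal of $\mathfrak h_Y$ is a variation with infinite monodromy, so its period map is not constant. That period map is an algebraic morphism followed by a closed immersion [BBT].

For an ideal $\mathfrak k$, let $\mathfrak k^\perp\subset\mathrm{End}\,\mathcal V$ be its orthogonal for the trace form. This subbundle is flat and graded. Its part of degree $-1$ is the orthogonal complement of $\mathfrak k^{-1}$ for the Hodge metric.

Suppose $Y$ is smooth, and fix a fibre $V$ of $\mathcal V|_Y$. Let $P\to Y$ be the algebraic $\mathbf H_Y$-torsor whose points are the maps $p:\mathcal V_y\to V$ obtained by following parallel transport with an element of $\mathbf H_Y(\mathbb C)$. Put $\phi(p)=pL_y\in\check D_Y$.

We use the Ax–Schanuel theorem for $P$, proved in [BCFN] and [BT].

**Theorem 1.3.** *Let $S\subset Y$ be a simply connected, Zariski dense submanifold, and $\hat S\subset P$ a horizontal lift. The Zariski closure of $\hat S$ has dimension at least $\dim S+\dim\mathbf H_Y$.*

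**Corollary 1.4.** *Let $I$ be the Zariski closure of $\phi(\hat S)$ in $\check D_Y$. Then $\operatorname{codim}I\le\dim Y-\dim S$. If equality holds, $\hat S$ is Zariski dense in $\phi^{-1}(I)$.*

*Proof.* The map $P\to Y\times\check D_Y$ is smooth and surjective. Its fibres are connected, being cosets of parabolic subgroups. So $\phi^{-1}(I)$ is irreducible of dimension $\dim Y+\dim\mathbf H_Y-\operatorname{codim}I$, and it contains $\hat S$. ∎

## 2. Geodesic products

**Definition 2.1.** A $\mathbb Q$-simple ideal $\mathfrak q\subset\mathfrak h_Y$ is *full* if $\mathfrak q^{<0}=\mathfrak q^{-1}\subset T_yY$ for all $y\in Y_{\rm sm}$. The corresponding factor of $D_Y$ is then a Hermitian symmetric domain.

**Definition 2.2.** A *geodesic product* consists of a closed subvariety $Y\subset M$, a dense Zariski open subset $Y^\circ\subset Y_{\rm sm}$, and a decomposition
$$\mathfrak h_Y=\mathfrak s\oplus\mathfrak r\oplus\mathfrak t$$
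into rational ideals. With $\mathfrak k=\mathfrak s\oplus\mathfrak r$, we require:

(a) $\mathfrak s$ is a sum of full ideals;

(b) on $Y^\circ$, the space $\mathfrak f_y=T_yY\cap\mathfrak k$ has constant dimension, and
$$T_yM=\mathfrak f_y\oplus(T_yM\cap\mathfrak k^\perp).\tag{3}$$

These conditions give an orthogonal decomposition
$$T_yY=\mathfrak s^{-1}\oplus(T_yY\cap\mathfrak r)\oplus(T_yY\cap\mathfrak t).$$
The three components of the period map therefore have constant ranks with sum $\dim Y$. They identify $Y^\circ$ locally with a Riemannian product $D\times Z\times T$, where $D$ is open in the symmetric domain $D_{\mathfrak s}$.

A *slice* is a submanifold of $M$ with a non-empty open subset of the form $D'\times Z\times\{t\}$, where $D'\subset D$ is totally geodesic. A *fibre* is the closure of a connected component of a fibre of the period map of $\mathfrak t$ on $Y^\circ$.

**Lemma 2.3.** *The fibres are totally geodesic subvarieties of bounded degree. Every slice is totally geodesic and lies in a fibre. If $\mathfrak t\ne0$, no slice is rigid.*

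*Proof.* The fibres are algebraic and of bounded degree by (H3). By (3), the normal bundle of a fibre over $Y^\circ$ is the holomorphic subbundle $TM\cap\mathfrak k^\perp$. So the fibres are totally geodesic. The assertion on slices follows locally from the product structure, and globally by analytic continuation.

If $\mathfrak t\neq0$, then $\dim T>0$ by (H3). A non-zero tangent vector to $T$ at $t$ defines a normal field along $D\times Z\times\{t\}$. As a section of $\mathrm{End}\,\mathcal V$, this field is flat and of constant type $(-1,1)$. It is therefore parallel in $\mathfrak{gl}^{-1}$, and hence in $TM$. ∎

We now derive the corollaries from Theorem 0.2.

*Proof of Corollary 0.3.* Take $\Sigma=\{S\}$. The Zariski closure $Y$ of $S$ is a geodesic product with slice $S$. Since $S$ lies in a fibre, that fibre is $Y$. So $\mathfrak t=0$ and $Y$ is totally geodesic. By (3) and semicontinuity we also obtain
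$$T_yM=T_yY\oplus(T_yM\cap\mathfrak h_Y^\perp)\qquad\text{for all }y\in Y_{\rm sm}.\tag{4}$$

Next let $\Sigma$ consist of the smooth loci of the rigid totally geodesic subvarieties in a Zariski closed set $E$. By Lemma 2.3, each $Y_j$ has $\mathfrak t=0$, so it is a totally geodesic subvariety of $E$.

Each $Y_j$ is also rigid. Indeed, the connection is real analytic, so a local parallel normal field would continue along all paths in the smooth locus of $Y_j$. It would then restrict to such a field on a member of $\Sigma$. The maximal members are therefore among the $Y_j$. ∎

*Proof of Corollary 0.4.* Let $\Sigma$ consist of all totally geodesic submanifolds of dimension less than $m$. Suppose that some $Y_j$ equals $M$. Then $\mathfrak h_M$ is one of $\mathfrak s,\mathfrak r,\mathfrak t$. In the first case $M$ is of Shimura type. In the other two, the slices are open sets or points. All three cases are excluded, which proves (i).

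By Lemma 2.3, each member of $\Sigma$ lies in a fibre of some $Y_j\ne M$. The maximal proper totally geodesic subvarieties are therefore fibres, which proves (ii).

A rigid fibre has $\mathfrak t=0$ and equals $Y_j$. A parallel normal field $\nu$ satisfies $R(X,\bar X)\nu=0$ for tangent vectors $X$, which is impossible in negative bisectional curvature. This proves (iii). ∎

*Proof of Corollary 0.5.* The graph of an isometry is totally geodesic in $M\times M$, for the variation $\mathrm{pr}_1^*\mathbb V\oplus\mathrm{pr}_2^*\mathbb V$. Apply Theorem 0.2 to all such graphs, and let $Y$ be one of the resulting products.

Since $Y$ dominates both factors, $\mathfrak h_Y\subset\mathfrak h_M\oplus\mathfrak h_M$ maps onto both. So every non-zero rational ideal maps onto at least one. As $M$ is not of Shimura type, $\mathfrak s=0$. The graphs are then tangent to $\mathfrak r$, so $\mathfrak r$ maps onto both factors. The ideal $\mathfrak t$ commutes with $\mathfrak r$ and must vanish. Thus the graphs are open in $Y$, which proves the first assertion.

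By (4), $\mathfrak h_Y\ne\mathfrak h_M\oplus\mathfrak h_M$. Hence $\mathfrak h_Y$ is the graph of an automorphism of $\mathfrak h_M$. For $\mathcal M_g$ we have $\mathfrak h_M=\mathfrak{sp}_{2g}$, whose automorphisms are inner over $\mathbb C$. So the invariant part of $\mathrm{Hom}(\mathrm{pr}_1^*\mathbb V,\mathrm{pr}_2^*\mathbb V)$ on $Y_{\rm sm}$ has rank one. By the theorem of the fixed part, it is spanned by an isogeny of Jacobians.

Bardelli and Pirola [BP] proved that a curve whose Jacobian is isogenous to that of a very general curve $C$ of genus $g\ge4$ is isomorphic to $C$. The second assertion follows by continuity. ∎

**Example 2.4.** Let $T\subset\mathcal A_2$ be a Hodge generic curve, and let $Y\subset\mathcal A_3$ be the closure of the image of $\mathcal A_1\times T$. Then $\mathfrak h_Y=\mathfrak{sl}_2\oplus\mathfrak{sp}_4$. Choose a general point $y\in Y$ and a vector $u\in\mathfrak h_Y^{-1}\setminus T_yY$.

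A general complete intersection of large degree, subject to the following conditions, is an irreducible threefold: it contains $Y$ and a Hodge generic point of $\mathcal A_3$, and it is smooth at $y$ with tangent space $T_yY\oplus\mathbb Cu$. Its smooth locus $M$ has $\mathfrak h_M=\mathfrak{sp}_6$ by (H1), and satisfies the hypotheses of Corollary 0.4.

By Corollary 0.4(i), $M$ contains finitely many totally geodesic surfaces. By (4), $Y\cap M$ is not one of them. The curves $\mathcal A_1\times\{t\}$ are totally geodesic in $\mathcal A_3$, hence in $M$. All but finitely many of them are therefore maximal.

## 3. Proof of the main theorem

We first give a criterion for the existence of full ideals.

**Lemma 3.1.** *Let $Y$ be a subvariety and $\mathfrak h=\mathfrak h_Y$. There is a dense Zariski open subset $Y^\circ\subset Y_{\rm sm}$ with the following property. For $y\in Y^\circ$, every $\mathfrak h^0$-submodule of $\mathfrak h^{-1}$ contained in $T_yY$ lies in the sum of the full ideals.*

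*Proof.* Choose a Cartan subalgebra inside $\mathfrak h^0$ and a system of simple roots of non-negative degree. For a simple root $\alpha$ of positive degree, let $\mathfrak u_\alpha$ be the sum of the root spaces in $\mathfrak h^{-1}$ whose root involves $\alpha$. Then $\mathfrak h^{-1}=\bigoplus\mathfrak u_\alpha$. The non-zero $\mathfrak u_\alpha$ are irreducible $\mathfrak h^0$-modules with distinct central characters [ABS].

Let $P_\alpha$ be the maximal parabolic subgroup attached to $\alpha$. The period map induces an equivariant map from the universal cover of $Y_{\rm sm}$ to $\mathbf H_Y(\mathbb C)/P_\alpha$. This map is not constant, because the monodromy is Zariski dense. Its differential is the projection $T_yY\to\mathfrak u_\alpha$.

Choose $Y^\circ$ so that all these projections are non-zero on it. For each complex simple ideal $\mathfrak h_1$, also remove the Zariski closed set $\{y:\mathfrak h_1^{-1}\subset T_yY\}$ unless it is all of $Y_{\rm sm}$.

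A submodule of $\mathfrak h^{-1}$ is a sum of some of the $\mathfrak u_\alpha$. So suppose that $\mathfrak u_\alpha\subset T_yY$ with $y\in Y^\circ$.

Since $T_yY$ is abelian, $\mathfrak u_\alpha$ commutes with each $X=\sum X_\beta\in T_yY$. Comparing central characters, it commutes with each $X_\beta$. Its centralizer in $\mathfrak u_\beta$ is thus a non-zero submodule, and $[\mathfrak u_\alpha,\mathfrak u_\beta]=0$ for all $\beta$.

Every $\mathfrak u_\beta$ is non-zero, so all simple roots have degree $0$ or $1$. A lowest weight vector of $\mathfrak u_\alpha$ is therefore killed by every negative simple root vector. It is the lowest root vector of the complex simple ideal $\mathfrak h_1$ containing it. It follows that $\mathfrak h_1^{<0}=\mathfrak u_\alpha$. By the choice of $Y^\circ$, we have $\mathfrak h_1^{<0}\subset TY$ on all of $Y_{\rm sm}$.

It remains to show that the $\mathbb Q$-simple ideal $\mathfrak q\supset\mathfrak h_1$ is full. Write $\check D_Y=\check D_1\times\check D_2$, where $\check D_1$ corresponds to $\mathfrak h_1$. Through any $y'\in Y_{\rm sm}$ passes a submanifold $\ell$ which the period map identifies with an open subset of $\check D_1\times\{\mathrm{pt}\}$. Let $Y'$ be its Zariski closure in $Y_{\rm sm}$.

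The algebra $\mathfrak h_{Y'}\subset\mathfrak h$ contains $\mathfrak h_1^{-1}$ and its adjoint $\mathfrak h_1^{1}$, hence $\mathfrak h_1$. Being rational, it contains $\mathfrak q$. Corollary 1.4 for $\ell$, with $\dim I=\dim\ell$, gives $\dim Y'\ge\dim\check D_{Y'}$. So at smooth points of $Y'$ we have
$$TY'=\mathfrak h_{Y'}^{-1}=\mathfrak h_{Y'}^{<0}\supset\mathfrak q^{<0}.$$
By continuity, $\mathfrak q^{<0}=\mathfrak q^{-1}\subset T_{y'}Y$. ∎

Let $\mathcal G\to M$ be the bundle of triples $z=(x,U,U')$, where $U$ and $U'$ are subspaces of $\mathcal W_x$. It is projective over $M$ and has a flat algebraic connection. A submanifold $S$ has the horizontal *lift*
$$s\mapsto(s,W_S,W_S^\perp).$$

**Assumption 3.2.** Until the last proof of this section, $\Sigma$ is a collection of totally geodesic submanifolds whose lifts have irreducible Zariski closure $\mathcal Z\subset\mathcal G$. We write $Y$ for the image of $\mathcal Z$ in $M$. We shrink the set $Y^\circ$ of Lemma 3.1 so that $e(\mathfrak k)=\dim(T_yY\cap\mathfrak k)$ is constant on it for every rational ideal $\mathfrak k\subset\mathfrak h_Y$.

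The closed condition $L_y\subset U$ holds on $\mathcal Z$. For $z=(y,U,U')\in\mathcal Z$ with $y\in Y^\circ$, put
$$\mathcal D_z=\{X\in T_yY:\nabla_X\Omega\in U\}.$$
Let $\mathcal Z^\circ$ be a smooth dense Zariski open subset of $\mathcal Z$, lying over $Y^\circ$, on which $\dim\mathcal D_z$ takes a constant value $d$.

By Lemma 1.2, $\mathcal D=TS$ along the lift of any $S\in\Sigma$. So the horizontal lift of $\mathcal D$ has integral manifolds in $\mathcal Z^\circ$ through a Zariski dense set of points. It is therefore tangent to $\mathcal Z^\circ$ and involutive, and it defines a foliation.

The leaves of this foliation need not be totally geodesic. We apply Ax–Schanuel to a very general leaf and then return to $\Sigma$ by algebraicity. Related arguments in families appear in [BKU] and [BUr].

**Proposition 3.3.** *There is a rational ideal $\mathfrak k\subset\mathfrak h_Y$ such that every $z=(y,U,U')\in\mathcal Z^\circ$ has the following properties, where $e=e(\mathfrak k)$.*

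*(i) $\mathcal D_z\subset\mathfrak k$.*

*(ii) The map $\mathfrak k\to\mathcal W_y/U$, $X\mapsto X\Omega$, has rank at most $e-d$.*

*(iii) $Q_y\,z\subset\mathcal Z$, where $Q_y$ is the stabilizer of $L_y$ in the connected complex group with Lie algebra $\mathfrak k$.*

*Proof.* For fixed $\mathfrak k$, these conditions are Zariski closed in $\mathcal Z^\circ$. For (iii) this holds because the groups $Q_y$ form a smooth group scheme $Q$, so that $Q\times_{Y^\circ}\mathcal Z^\circ\to\mathcal Z^\circ$ is open.

There are finitely many ideals, and the points of $\mathcal Z^\circ$ over Hodge generic points of $Y$ are Zariski dense. It thus suffices to find an ideal $\mathfrak k$ for each such point $z$.

A small piece of the leaf through $z$ is a horizontal section over a $d$-dimensional submanifold $S'\subset Y^\circ$. Let $Y'$ be the Zariski closure of $S'$ in $Y^\circ$. It contains a Hodge generic point of $Y$, so (H1) shows that $\mathfrak k=\mathfrak h_{Y'}$ is a rational ideal of $\mathfrak h_Y$.

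By analytic continuation, it is enough to check (i)–(iii) on a non-empty open part of the leaf. We may therefore shrink $S'$ into $Y'_{\rm sm}$. There $TS'\subset TY'\subset TY\cap\mathfrak k$. This proves (i) and shows that $\dim Y'\le e$.

Take $P$, $\phi$, $\hat S'$ and $I$ as in Corollary 1.4, for $S'\subset Y'_{\rm sm}$. In the flat frame $\hat S'$, the spaces $U$ and $U'$ are constant, and $I\subset\mathbb P(U)$. Let $\rho$ be the rank in (ii) at a point $s\in S'$. Then
$$\dim Y'-d\ \le\ \rho\ \le\ \operatorname{codim}I\ \le\ \dim Y'-d.$$
The first inequality holds because $T_sY'\to\mathcal W_s/U$ has kernel $T_sS'$. The second holds because $I\subset\check D_{Y'}\cap\mathbb P(U)$. The third is Corollary 1.4.

So all three are equalities. This proves (ii), and shows that $\hat S'$ is Zariski dense in $\phi^{-1}(I)$.

The morphism
$$P\to\mathcal G,\qquad (p:\mathcal V_y\to V)\mapsto(y,\,p^{-1}U,\,p^{-1}U')$$
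sends $\hat S'$ into $\mathcal Z$. Hence it sends $\phi^{-1}(I)$ into $\mathcal Z$. Since $\phi(pq^{-1})=\phi(p)$ for $q\in Q_y$, we obtain (iii). ∎

**Proposition 3.4.** *$Y$ is a geodesic product, and each $S\in\Sigma$ whose lift meets $\mathcal Z^\circ$ is a slice of it.*

*Proof.* Take $\mathfrak k$ from Proposition 3.3. Let $\mathfrak s$ be the sum of the full ideals contained in $\mathfrak k$. Write $\mathfrak k=\mathfrak s\oplus\mathfrak r$ and $\mathfrak h_Y=\mathfrak k\oplus\mathfrak t$, and put $\mathfrak f=TY\cap\mathfrak k$.

Let $s\in S$ have its lift in $\mathcal Z^\circ$, and set
$$A=\{X\in\mathfrak k^{-1}:X\Omega\in W_S\},\qquad B=\mathfrak f_s\cap N_sS.$$
By 3.3(i), $\mathfrak f_s=T_sS\oplus B$, so $\dim B=e-d$. By 3.3(ii), $A$ has codimension at most $e-d$ in $\mathfrak k^{-1}$. By Lemma 1.2 and (1), $A$ is orthogonal to $N_sS$. We obtain an orthogonal decomposition
$$\mathfrak k^{-1}=A\oplus B.\tag{5}$$

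The orthogonal complement of $\mathfrak f_s$ in $T_sM$ is orthogonal to both $A$ and $B$, so it lies in $\mathfrak k^\perp$. Thus $\dim(T_yM\cap\mathfrak k^\perp)\ge m-e$ for a Zariski dense set of points $y$, and hence on all of $Y^\circ$. Since $\mathfrak k\cap\mathfrak k^\perp=0$, this gives (3). So $Y$ is a geodesic product.

We now show that $B\subset\mathfrak s$. By (2), the spaces $\hat F_y=\mathbb C\Omega\oplus\mathfrak f_y\Omega$ form an algebraic subbundle of $\mathcal W|_{Y^\circ}$. At all points $s$ as above, $\hat F_s\cap W_S^\perp$ contains $B\Omega$. The closed condition
$$\dim(\hat F_y\cap U')\ge e-d$$
therefore holds at every point of $\mathcal Z$ over $Y^\circ$.

Let $k$ belong to the connected group with Lie algebra $\mathfrak k^0$, a subgroup of $Q_s$. By 3.3(iii), the point $(s,kW_S,kW_S^\perp)$ lies in $\mathcal Z$. Hence
$$\dim(k^{-1}\hat F_s\cap W_S^\perp)\ge e-d.$$
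On the other hand,
$$k^{-1}\hat F_s=\mathbb C\Omega\oplus(\mathrm{Ad}(k^{-1})\mathfrak f_s)\Omega\ \subset\ \mathbb C\Omega\oplus\mathfrak k^{-1}\Omega.$$
By (1) and (5), the space on the right meets $W_S^\perp$ exactly in $B\Omega$, which has dimension $e-d$. It follows that $B\subset\mathrm{Ad}(k^{-1})\mathfrak f_s$.

So all the spaces $\mathrm{Ad}(k)B$ lie in $\mathfrak f_s\subset T_sY$. Their sum is an $\mathfrak h_Y^0$-module, because $\mathfrak t$ commutes with $\mathfrak k$. Lemma 3.1 gives $B\subset\mathfrak s$.

Consequently $T_sY\cap\mathfrak r\subset T_sS\subset\mathfrak k$ on a non-empty open subset of $S$. There $S$ is locally $D'\times Z\times\{t\}$. The factor $D'$ is totally geodesic because $S$ is. ∎

*Proof of Theorem 0.2.* We use Noetherian induction on the Zariski closure in $\mathcal G$ of the union of the lifts. Let $\mathcal Z_i$ be its irreducible components. Each lift is connected, so it lies in some $\mathcal Z_i$, and the lifts contained in $\mathcal Z_i$ are dense in it.

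Proposition 3.4 treats the members whose lift lies in $\mathcal Z_i$ and meets $\mathcal Z_i^\circ$. These members are Zariski dense in the resulting product. The remaining lifts lie in the strictly smaller closed set $\bigcup_i(\mathcal Z_i\setminus\mathcal Z_i^\circ)$, and the induction hypothesis applies to them. ∎

## 4. Proof of algebraicity for closed analytic subsets

We project to the Shimura factor. The use of Ratner's theorem on that factor follows [UY] and [HSYZ, Proposition 3.3].

*Proof of Theorem 0.6.* Let $S$ be the analytic set and $Y$ its Zariski closure. By the proof of Corollary 0.3, $Y$ is a geodesic product with $\mathfrak t=0$, and $S$ has an open subset $D'\times Z$. It suffices to show that $D'$ is open in $D_{\mathfrak s}$. We may assume $\mathfrak s\neq0$.

The period map of $\mathfrak s$ is a submersion
$$f:Y_{\rm sm}\to X=\Gamma\backslash D_{\mathfrak s},$$
where $\Gamma$ is a neat arithmetic group. By Borel's theorem [Bo], every holomorphic map from a quasi-projective variety to $X$ is algebraic. By [Ve], $f$ is therefore topologically locally trivial over a dense Zariski open subset $X^\circ$.

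The irreducible analytic set $S_1=S\cap f^{-1}(X^\circ)$ is tangent to the fibre directions of $f$ on an open subset. It is therefore a union of connected components of fibres. Over a small ball in $X^\circ$, the preimage under $f$ has finitely many components, each with connected fibres and a holomorphic section. Pulling back $S_1$ by these sections shows that $f(S_1)$ is a closed analytic subset of $X^\circ$, of dimension $\dim D'$.

Let $\pi:D_{\mathfrak s}\to X$ be the projection. Extend $D'$ to a complete totally geodesic subdomain $D''$, and choose $o\in D''$ with $\pi(o)\in X^\circ$. The set $D''\cap\pi^{-1}(X^\circ)$ is connected and dense in $D''$. Analytic continuation gives
$$\overline{\pi(D'')}\cap X^\circ\subset f(S_1).\tag{6}$$

Write $D''=G''o$, where $G''$ is a connected semisimple group without compact factors, possibly trivial. By Ratner's theorem [Ra], there is a closed connected group $R\supset G''$ such that $\overline{\Gamma G''}=\Gamma R$ and $\Gamma\cap R$ is a lattice in $R$.

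By (6), the orbit $Ro$ has the same real dimension as $D''$. So $D''$ is open and closed in $Ro$, and equals it. Thus $(\Gamma\cap R)\backslash D''$ is a Hermitian locally symmetric manifold of finite volume. Such a manifold is quasi-projective [BB], [Mk], and its map to $X$ is algebraic by Borel's theorem.

Hence $\pi(D'')$ lies in a subvariety of $X$ of dimension $\dim D''$. It is also Zariski dense in $X$, because $S$ is Zariski dense in $Y$. Therefore $D''=D_{\mathfrak s}$, and $S=Y$. ∎
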